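# The positive Whitehead double of the left-handed trefoil is not slice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the untwisted, positively clasped Whitehead double of the left-handed trefoil has infinite order in the smooth concordance group. More generally, the two untwisted Whitehead doubles of any nontrivial positive or negative knot are linearly independent. We glue the branched double cover of a hypothetical slice disk into a blown-up elliptic surface, and compute a Donaldson invariant of the result twice: once by an energy estimate, and once by localization to the reducibles.

The first part, which may be read on its own, proves the required localization formula for $SO(3)$ monopoles without any gluing hypothesis.

## 1. Introduction

Freedman proved that knots with Alexander polynomial one are topologically slice [FQ]. This applies to the untwisted Whitehead doubles $\mathrm{Wh}_\pm(K)$ of any knot $K$, where the sign is that of the clasp. Problem 1.38 of Kirby's list [Ki] asks whether such a double can be smoothly slice when $K$ is not. The problem is open; see [Sa] for a recent discussion.

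The known obstructions require the clasp and the companion to have the same sign, in one sense or another. Cochran and Gompf [CG] showed that $\mathrm{Wh}_+(K)$ is not slice for a class of knots including the right-handed trefoil $T_{2,3}$. Rudolph [Ru] did so for nontrivial strongly quasipositive knots, and Hedden [He] for knots with $\tau(K)>0$. Instantons give infinite independent families of positive doubles of positive torus knots [HK, NST]. Lewark and Zibrowius [LZ] found knots for which neither double is slice, by arranging for two notions of sign to disagree.

None of this decides the simplest case of opposite signs, the positive double of the left-handed trefoil. This knot bounds null-homologous disks in definite 4-manifolds of both signs (compare [CHH]), and its branched double cover bounds simply connected definite manifolds of both signs. Invariants which are monotone under definite cobordisms are therefore trivial for it. These include $\tau$, the correction terms, and the filtered instanton invariants of [Dae, NST].

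In [ME], Miller Eismeier treats reducible connections as points with nontrivial stabilizer for a compact group acting on a framed configuration space. The resulting Tate homology ignores the free orbits, and so can be computed without understanding them. Bubbling is dealt with by dimension alone.

In this paper, we use a similar localization for the circle action on the space of $SO(3)$ monopoles. This gives an obstruction which is not monotone under definite cobordisms, and the following is our main theorem.

**Theorem 1.1.** *Let $K_1,\dots,K_s$, with $s\ge 1$, be knots each of which becomes the left-handed trefoil after a sequence (possibly empty) of changes of negative crossings to positive crossings. Then $\mathrm{Wh}_+(K_1)\#\cdots\#\mathrm{Wh}_+(K_s)$ is not smoothly slice. In particular, the positive Whitehead double of the left-handed trefoil has infinite order in the smooth concordance group.*

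This answers Kirby's question, for both clasps, on a class containing all torus knots.

**Corollary 1.2.** *If a nontrivial knot $K$ has a diagram whose crossings all have the same sign, then $\mathrm{Wh}_+(K)$ and $\mathrm{Wh}_-(K)$ are linearly independent in the smooth concordance group.*

Both statements follow from a theorem about a single homology sphere.

**Theorem 1.3.** *The manifold $Y=S^3_{-1/2}(T_{2,3}\#T_{2,3})$ is not the boundary of a compact 4-manifold $B$ such that $H_1(B;\mathbb Z/2)=0$ and $H_2(B;\mathbb Z)/\mathrm{Tors}$ has a basis (possibly empty) of pairwise orthogonal classes of square $-1$, each represented by an embedded torus.*

The tori cannot be replaced by surfaces of genus two, as the manifold $W$ of Section 6 shows.

Our main tool is a localization formula. Let $Z$ be a closed 4-manifold with $H_1(Z;\mathbb Z/2)=0$ and $b^+\ge3$ odd, and put $p=-\frac32(1+b^+)$. Let $w\in H^2(Z;\mathbb Z)$ satisfy $w^2\equiv p \pmod 4$ and pair oddly with some embedded sphere. The $SO(3)$ bundle with $w_2\equiv w$ and $p_1=p$ has a zero-dimensional instanton moduli space. Its signed count is the Donaldson invariant $D^w_Z$, which up to sign depends only on $w$ modulo $2$. We write $d(\mathfrak s)$ for the expected dimension of the Seiberg–Witten moduli space of a spin$^c$ structure $\mathfrak s$.

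**Theorem 1.4.** *Let $\Lambda\in H^2(Z;\mathbb Z)$ satisfy $\Lambda-w\equiv w_2(Z) \pmod 2$, and put*
$$n=\tfrac14\big(p+\Lambda^2-\sigma(Z)\big),\qquad \ell(\mathfrak s)=\tfrac14\big((c_1(\mathfrak s)-\Lambda)^2-p\big).$$
*Suppose that $n\ge1$, and that $d(\mathfrak s)=0$ and $\ell(\mathfrak s)\le0$ whenever $SW_Z(\mathfrak s)\ne0$. Then*
$$2^{n-1}D^w_Z=\sum_{\ell(\mathfrak s)=0}\epsilon(\mathfrak s)\,SW_Z(\mathfrak s),$$
*where the sign $\epsilon(\mathfrak s)=\pm1$ depends on $\mathfrak s$ only through $c_1(\mathfrak s)$ modulo torsion.*

**Remark 1.5.** The $SO(3)$-monopole cobordism is due to Pidstrigach–Tyurin [PT] and Okonek–Teleman [OT]. The formula above is the degree-zero case of a theorem of Feehan and Leness [FL1, Theorem 1.2]. That theorem assumes the conjecture [FKLM, Conjecture 3.1] that reducibles with zero Seiberg–Witten invariant contribute nothing, which is proved in [FL2] subject to a gluing hypothesis. We prove the case we need directly. Two other ingredients are also borrowed: comparing two choices of $\Lambda$ comes from [FKLM], and emptying moduli spaces by Chern–Simons estimates goes back to Fintushel–Stern [FS1] and Furuta [Fu].

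### Convention

Manifolds of dimension three and four are smooth, connected and oriented. We identify homology classes with their Poincaré duals.

### Organization

Part 1 proves Theorem 1.4. Section 2 describes the configuration spaces and their fixed points. Section 3 introduces enough holonomy perturbations that every configuration with nonzero spinor solves some perturbed equation, and Section 4 proves compactness for them. In Section 5 we localize over a finite-dimensional family of perturbations in which the unwanted reducibles are null-homologous.

Part 2 uses only the statement of Theorem 1.4. Section 6 builds a closed manifold from $B$, and Section 7 expresses its Seiberg–Witten invariants through three numbers which are not all zero. Section 8 shows that one of its Donaldson invariants vanishes. In Section 9 we deduce that all three numbers vanish, and apply this to knots.

# Part 1. Moduli spaces of $SO(3)$ monopoles

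## 2. Configuration spaces and their fixed points

Let $Z,w,\Lambda$ be as in Theorem 1.4. Fix a spin$^c$ structure with spinor bundles $S^\pm$ and $c_1(S^+)=\Lambda-w$, and a Hermitian line bundle $\delta$ with $c_1(\delta)=w$. Give both of them smooth connections. For $\ell\ge0$, let $E_\ell$ be the rank two Hermitian bundle with determinant $\delta$ and $p_1(\mathfrak{su}(E_\ell))=p+4\ell$. We call $\ell$ the *level*.

Because $w$ is odd on a sphere, no $\mathfrak{su}(E_\ell)$ has a flat connection. By the generic metrics theorem ([DK, Section 4.3], [KM1, Section 2]), we may fix a metric for which there are no projectively anti-self-dual (ASD) connections at positive levels, and finitely many at level zero, all irreducible and regular.

A *configuration* is a pair $(A,\Phi)$ of class $L^6_1$, where $A$ is a unitary connection on $E_\ell$ inducing the given one on $\delta$, and $\Phi$ is a section of $S^+\otimes E_\ell$. The group of $L^6_2$ gauge transformations of determinant one acts freely where $\Phi\ne0$. We write $\mathcal B_\ell$ for the space of configurations modulo gauge.

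Identify $\Lambda^+$ with $\mathfrak{su}(S^+)$ by Clifford multiplication, and let $(\Phi\Phi^*)_{00}$ be the component of $\Phi\Phi^*$ in $\mathfrak{su}(S^+)\otimes\mathfrak{su}(E_\ell)$. Each of the other three components has squared norm at most $|\Phi|^4/4$, so
$$\langle(\Phi\Phi^*)_{00}\Phi,\Phi\rangle\ge\tfrac14|\Phi|^4. \tag{2.1}$$
Writing $F_A$ for the trace-free curvature, the monopole map is
$$\mathfrak S(A,\Phi)=\big(F_A^+-(\Phi\Phi^*)_{00},\ D_A\Phi\big)\in L^6\big(\Lambda^+\otimes\mathfrak{su}(E_\ell)\big)\oplus L^6(S^-\otimes E_\ell).$$
Modulo gauge, its linearization has index $-8\ell+2(n+\ell)=2n-6\ell$.

Scalar multiplication on $\Phi$ gives an action of $\mathbb T=U(1)/\{\pm1\}$ on $\mathcal B_\ell$. A configuration with $\Phi\ne0$ is *reducible* if $\Phi$ lies in $S^+\otimes L$ for an $A$-parallel line subbundle $L$, and *irreducible* otherwise. A gauge transformation taking $(A,\Phi)$ to $(A,\zeta\Phi)$, with $\Phi\neq0$ and $\zeta\ne\pm1$, is parallel with eigenvalues $\zeta^{\pm1}$. So $\mathbb T$ acts freely on the irreducibles. It fixes the reducibles and the configurations with $\Phi=0$.

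The *type* of a reducible is the spin$^c$ structure $\mathfrak s$ with spinor bundles $S^\pm\otimes L$. Since $c_1(\mathfrak s)-\Lambda=2c_1(L)-w$, its level is $\ell(\mathfrak s)$. The reducibles of type $\mathfrak s$ form a copy $\mathcal B_{\mathfrak s}$ of the space of Seiberg–Witten configurations with nonzero spinor, which is weakly equivalent to $\mathbb{CP}^\infty$.

On $\mathcal B_{\mathfrak s}$, the map $\mathfrak S$ takes values in $L^6(i\Lambda^+)\oplus L^6(S^-\otimes L)$, where $i\mathbb R\subset\mathfrak{su}(E_\ell)$ is the diagonal part. Up to positive constants it is the Seiberg–Witten map, perturbed by a fixed 2-form. By our choice of metric, these Seiberg–Witten equations have no solution with zero spinor.

## 3. Perturbations and transversality

Our perturbations are modeled on the interior holonomy perturbations of [Kr] and [ME]. We use paths in place of loops, and we allow coefficients of class $L^6$.

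A *probe* $\gamma$ consists of a smooth isotopy $(\phi_t)_{0\le t\le1}$ of $Z$ with $\phi_0=\mathrm{id}$, and a smooth section $s$ of $S^+$ with $|s|\le1$. Put $\widehat\Phi=\Phi/\sqrt{1+|\Phi|^2}$, so that contraction gives a section $\langle\widehat\Phi,s\rangle$ of $E_\ell$. Define a continuous section $u_\gamma=u_\gamma(A,\Phi)$ of $E_\ell$ as follows: $u_\gamma(z)$ is the $A$-parallel transport of $\langle\widehat\Phi,s\rangle(\phi_1(z))$ back to $z$ along $t\mapsto\phi_t(z)$.

We have $|u_\gamma|\le1$. The section $u_\gamma$ depends smoothly on $(A,\Phi)$ in the $C^0$ norms, and each derivative is bounded independently of the configuration and the level.

Fix a countable $C^1$-dense set of probes. Every smooth path is the track of a point under some isotopy. Hence the vectors $u_\gamma(z)$ span the fiber of the smallest parallel subbundle $E'$ with $\Phi\in S^+\otimes E'$. This subbundle is $E_\ell$ at an irreducible, and $L$ at a reducible.

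Enumerate the pairs of probes as $(\gamma_j,\gamma_j')$. A *perturbation* $q$ is a sequence of coefficients $\omega_j\in L^6(\Lambda^+\otimes\mathbb C)$ and $\eta_j\in L^6(S^-)$ with
$$\|q\|=\sum_jC_j\big(\|\omega_j\|_6+\|\eta_j\|_6\big)<\infty.$$
Here $C_j\ge1$ bounds the first $j$ derivatives of $u_{\gamma_j}$ and $u_{\gamma_j}u_{\gamma'_j}^*$. Perturbations form a separable Banach space $\mathcal P$. Writing $\Pi$ for orthogonal projection to $\Lambda^+\otimes\mathfrak{su}(E_\ell)$, set
$$q(A,\Phi)=\sum_j\Big(\Pi\big(\omega_j\otimes u_{\gamma_j}u_{\gamma'_j}^*\big),\ \eta_j\otimes u_{\gamma_j}\Big).$$

This is smooth in $(q,A,\Phi)$, and equivariant for gauge transformations and scalars. It vanishes when $\Phi=0$. Its derivative in $(A,\Phi)$ is compact, because it factors through $L^6_1\subset C^0$. It is bounded pointwise by $H_q=\sum_j(|\omega_j|+|\eta_j|)$, and $\|H_q\|_6\le\|q\|$. A *$q$-monopole* is a configuration $x$ with $\mathfrak S(x)=q(x)$.

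Let $\mathcal U_\ell\subset\mathcal B_\ell\times\mathcal P$ be the set of $(x,q)$ with $x$ an irreducible $q$-monopole. For $\ell(\mathfrak s)\ge0$, define $\mathcal U_{\mathfrak s}\subset\mathcal B_{\mathfrak s}\times\mathcal P$ in the same way using reducibles of type $\mathfrak s$.

**Proposition 3.1.** *The spaces $\mathcal U_\ell$ and $\mathcal U_{\mathfrak s}$ are Banach manifolds. Their projections $\pi$ to $\mathcal P$ are Fredholm, of indices $2n-6\ell$ and $d(\mathfrak s)$. The projection $\mathcal U_{\mathfrak s}\to\mathcal B_{\mathfrak s}$ is a homotopy equivalence.*

*Proof.* Let $x$ be irreducible. Since $Z$ is compact, finitely many $u_\gamma$ span every fiber of $E_\ell$, and their products $u_\gamma u_{\gamma'}^*$ span every fiber of $\mathrm{End}(E_\ell)$. A continuous surjection of vector bundles has a continuous right inverse. So $q\mapsto q(x)$ maps $\mathcal P$ onto the whole $L^6$ target of $\mathfrak S$. In the same way, at a reducible it maps onto $L^6(i\Lambda^+)\oplus L^6(S^-\otimes L)$. The first two assertions follow.

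These right inverses vary continuously near a given configuration. Thus $\mathcal U_{\mathfrak s}\to\mathcal B_{\mathfrak s}$ has local sections, and its fibers are affine subspaces of $\mathcal P$. A partition of unity gives a global section, and straight lines in the fibers give a deformation retraction onto it. ∎

Probes also let us compare different levels. Let $\mathcal H$ be the product of countably many copies of $L^2(\mathbb C\oplus\delta)$, with $\mathbb T$ acting with weight one on $\delta$. Define a gauge-invariant, $\mathbb T$-equivariant map
$$\iota(A,\Phi)=\big(\langle u_{\gamma_j},u_{\gamma'_j}\rangle,\ u_{\gamma_j}\wedge u_{\gamma_j'}\big)_j\in\mathcal H.$$

**Lemma 3.2.** *We have $\iota(A,\Phi)=0$ exactly when $\Phi=0$. If $\iota(x)=\iota(x')\ne0$, then $x$ and $x'$ have the same level and are gauge equivalent.*

*Proof.* The first assertion follows from the description of the span of the $u_\gamma$. For the second, continuity shows that the inner products and wedge products agree at every point and for every probe. So for each $z$ there is a unique isometry $g_z$ of determinant one taking every $u_\gamma(x)(z)$ to $u_\gamma(x')(z)$.

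By uniqueness and concatenation of paths, $g$ commutes with parallel transport. It is therefore an $L^6_2$ isomorphism of bundles with connection. Constant isotopies show that it takes $\widehat\Phi$ to $\widehat\Phi'$, and hence $\Phi$ to $\Phi'$. ∎

**Lemma 3.3.** *Let $\mathbf z\subset Z$ be finite. Suppose that $q_i\to q$, and that configurations $x_i$ converge to a configuration $x$ uniformly on compact subsets of $Z\setminus\mathbf z$, after identifications of determinant one over $Z\setminus\mathbf z$. Then $q_i(x_i)\to q(x)$ in $L^6$, and $\iota(x_i)\to\iota(x)$.*

*Proof.* For each probe, the points whose tracks meet $\mathbf z$ lie on finitely many smooth paths. At all other points $u_\gamma(x_i)\to u_\gamma(x)$. Now apply dominated convergence. ∎

## 4. Compactness

**Proposition 4.1.** *For $q$ in a bounded subset of $\mathcal P$, only finitely many levels and types support $q$-monopoles. Let $q_i\to q$, and let $x_i$ be $q_i$-monopoles of level $\ell$. After passing to a subsequence, one of the following holds.*

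1. *The $x_i$ converge in $\mathcal B_\ell$ to a $q$-monopole.*
2. *The $x_i$ converge as in Lemma 3.3 to a $q$-monopole of level $\ell'>\ell$.*

*Furthermore, each map $\pi:\mathcal U_{\mathfrak s}\to\mathcal P$ is proper.*

*Proof.* Let $(A,\Phi)$ be a $q$-monopole, and put $H=H_q$ and $\Psi=|\Phi|^4\Phi$. Kato's inequality gives $|\nabla_A\Psi|\ge5|\Phi|^4\,\big|d|\Phi|\big|$. Since $|D_A\Phi|\le H$, we obtain
$$|D_A\Psi|^2\le\big(|\Phi|^4H+\tfrac45|\nabla_A\Psi|\big)^2\le\tfrac{25}9|\Phi|^8H^2+|\nabla_A\Psi|^2 .$$
The integrated Weitzenböck formula holds for $L^6_1$ data by approximation. Together with the curvature equation and (2.1), it gives
$$\|D_A\Psi\|_2^2\ge\|\nabla_A\Psi\|_2^2+\int_Z\Big(\tfrac14|\Phi|^{12}-C(1+H)|\Phi|^{10}\Big).$$
Combining these and using Hölder's inequality, we find
$$\big\||\Phi|^2\big\|_6\le C'\|1+H\|_6 .$$
So $F_A^+$ is bounded in $L^6$. By the Chern–Weil formula, $\|F_A^+\|_2^2-\|F_A^-\|_2^2$ is a fixed positive multiple of $p+4\ell$. This bounds both $\ell$ and $\|F_A\|_2$.

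The rest is Uhlenbeck's argument, as in [DK, Section 4.4] and [Kr]. On a ball where the curvature is small in $L^2$, a Coulomb gauge [U1] gives a connection form $a$, small in $L^4$, with
$$(d^*+d^+)a+(a\wedge a)^+=F^+_A.$$
Multiplication by $a$ has small norm from $L^r_1$ to $L^r$ for $r=2,3$. Hence $a$ is bounded in $L^3_1\subset L^{12}$ on a smaller ball, and then in $L^6_1$. The Dirac equation bounds $\Phi$ in $L^6_1$ as well.

A subsequence of the $x_i$ therefore converges modulo gauge, weakly in $L^6_{1,\mathrm{loc}}$ and so locally uniformly, away from the finite set $\mathbf z$ where curvature concentrates. The limiting connection has finite energy, so by [U2] it extends to an $L^2_1$ connection on a bundle over $Z$. The same estimate shows that it is $L^6_1$ in Coulomb gauge. The limiting spinor lies in $L^{12}$ and has $D_A\Phi\in L^6$ off $\mathbf z$, so it too extends in $L^6_1$.

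By Lemma 3.3 the perturbation terms converge in $L^6$. So the limit is a $q$-monopole, and in Coulomb gauge the convergence is strong in $L^6_1$ away from $\mathbf z$. If $\mathbf z$ is empty, we are in case 1. Otherwise, the $L^6$ bound on $F^+$ shows that all of the lost energy belongs to $F^-$. The Chern–Weil formula then gives $\ell'>\ell$.

For a reducible, the curvature of $L$ is a closed form which is bounded in $L^2$ and whose self-dual part is bounded in $L^6$. It therefore represents one of finitely many classes and is bounded in $L^6$. The preceding estimates, applied to $L$, give a convergent subsequence. Its limit has nonzero spinor by our choice of metric. ∎

Fix a common regular value $q_0$ of all the maps $\pi$, and let $M_{\mathfrak s}\subset\mathcal U_{\mathfrak s}$ be the fiber over $q_0$. It is a closed oriented manifold. The estimates above still hold if we add a small 2-form to the reducible equations, so $M_{\mathfrak s}$ is cobordant in $\mathcal B_{\mathfrak s}$ to an ordinary Seiberg–Witten moduli space. Thus, for $d(\mathfrak s)\geq 0$,
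$$[M_{\mathfrak s}]=SW_Z(\mathfrak s)\in H_{d(\mathfrak s)}(\mathcal B_{\mathfrak s};\mathbb Z)=\mathbb Z. \tag{4.1}$$

## 5. Localization

### 5.1. A family of perturbations

Given a linear map $\Xi:\mathbb R^m\to\mathcal P$ and an open ball $P\subset\mathbb R^m$ about the origin, put
$$R_{\mathfrak s}=\{(y,t)\in\mathcal U_{\mathfrak s}\times P:\ \pi(y)=q_0+\Xi t\}.$$

**Lemma 5.1.** *We may choose $\Xi$ and $P$ so that $t\mapsto q_0+\Xi t$ is transverse to all the maps $\pi$, and so that $M_{\mathfrak s}$ is null-homologous in $R_{\mathfrak s}$ whenever $SW_Z(\mathfrak s)=0$.*

*Proof.* Only finitely many $M_{\mathfrak s}$ are nonempty. Let $M\subset\mathcal U$ be the disjoint union of the pairs $M_{\mathfrak s}\subset\mathcal U_{\mathfrak s}$ with $M_{\mathfrak s}\neq\varnothing$ and $SW_Z(\mathfrak s)=0$. By (4.1) and Proposition 3.1, $M$ is null-homologous in $\mathcal U$. It is therefore null-homologous in some compact set $\mathcal K$ with $M\subset \mathcal K\subset\mathcal U$.

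As $\pi$ is Fredholm, there is a linear map $\Xi_0:\mathbb R^{m_0}\to\mathcal P$ such that $(y,a)\mapsto\pi(y)-\Xi_0a$ is a submersion along $\mathcal K\times\{0\}$. Consequently there is an $\epsilon>0$ with the following property. For each continuous $e:\mathcal K\to\mathcal P$ with $\sup\|e\|<\epsilon$, there is a continuous map $(j,a):\mathcal K\to\mathcal U\times\mathbb R^{m_0}$ with
$$\pi(j(y))-\Xi_0a(y)=\pi(y)+e(y),$$
which equals $(y,0)$ wherever $e(y)=0$. To see this, cover $\mathcal K$ by finitely many charts in which the implicit function theorem applies. Split $e$ by a partition of unity, and make the corresponding corrections in turn. The same $\epsilon$ can be used for all linear maps sufficiently near $\Xi_0$.

Using another partition of unity, approximate $\pi-q_0$ on $\mathcal K$ by a map $\Xi_1b$. Here $\Xi_1:\mathbb R^{m_1}\to\mathcal P$ is linear, and $b:\mathcal K\to\mathbb R^{m_1}$ is continuous and vanishes on $M$. We may arrange that $e=q_0+\Xi_1b-\pi$ has norm less than $\epsilon$.

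Put $\Xi=\Xi_0\oplus\Xi_1$. For $P$ large, $(j,a,b)$ maps $\mathcal K$ into $\bigsqcup R_{\mathfrak s}$ and restricts to the inclusion on $M$. So $M$ is null-homologous there. The same construction works for every linear map near $\Xi$.

Finally, transversality holds for a dense set of linear maps by the Sard–Smale theorem. Indeed, $q_0$ is a regular value, and $\Xi\mapsto\Xi t$ is surjective for $t\ne0$. ∎

### 5.2. The compactification

Let $\overline{\mathcal M}\subset P\times\mathcal H$ be the set of pairs $(t,\iota(x))$, where $x$ is a $(q_0+\Xi t)$-monopole of any level. Proposition 4.1 and Lemmas 3.2 and 3.3 give the following.

- The projection $\mathrm{pr}:\overline{\mathcal M}\to P$ is proper. So $\overline{\mathcal M}$ is a locally compact metrizable $\mathbb T$-space.
- Finitely many levels occur, and the points of level at least $\ell$ form a closed set.
- Each level has its usual topology, except that the finitely many ASD connections over each $t$ are identified with one another. Indeed, a sequence whose limit has the same level cannot have a subsequence falling under case 2 of Proposition 4.1.
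- The fixed set $\mathcal F$ is the disjoint union of finitely many closed sets. These are the $R_{\mathfrak s}$ and, if there are any ASD connections, the set $R_{\mathrm{asd}}=P\times\{0\}$.

We use Alexander–Spanier cohomology with compact supports and rational coefficients. Its equivariant version is formed with $S^{2N+1}$ in place of $E\mathbb T$, for $N$ large. Let $h\in H^2(B\mathbb T)$ be the standard generator, so that $H^*_{\mathbb T,c}(\mathcal F)=H^*_c(\mathcal F)[h]$ in the relevant degrees.

Put $\mathcal N=(\overline{\mathcal M}\setminus\mathcal F)/\mathbb T$ and $\nu=m+2n-1$. The level zero part $\mathcal N_0$ is open in $\mathcal N$ and is a manifold of dimension $\nu$. It is oriented by Donaldson's orientation of the ASD operator [D1] and the complex orientation of the Dirac operator.

The complement of $\mathcal N_0$ has a finite closed filtration whose strata are manifolds of dimension at most $\nu-6$. Its compactly supported cohomology vanishes above that degree, so $H^\nu_c(\mathcal N)\cong H^\nu_c(\mathcal N_0)$. The connecting map of the pair $(\overline{\mathcal M},\mathcal F)$, followed by integration, therefore defines
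$$\mathrm{Res}:H^{\nu-1}_{\mathbb T,c}(\mathcal F)\longrightarrow H^\nu_c(\mathcal N)\longrightarrow\mathbb Q .$$
By exactness, $\mathrm{Res}$ vanishes on classes restricted from $\overline{\mathcal M}$. Its definition uses no description of a neighborhood of the points of positive level.

### 5.3. Proof of Theorem 1.4

Let $o\in H^m_c(P)$ be the orientation class. Since $h^{n-1}\mathrm{pr}^*o$ is defined on all of $\overline{\mathcal M}$, we have
$$\mathrm{Res}\big(h^{n-1}\mathrm{pr}^*o|_{R_{\mathrm{asd}}}\big)+\sum_{\mathfrak s}\mathrm{Res}\big(h^{n-1}\mathrm{pr}^*o|_{R_{\mathfrak s}}\big)=0. \tag{5.1}$$

On the oriented manifold $R_{\mathfrak s}$, the class $\mathrm{pr}^*o$ is Poincaré dual to $\pm[M_{\mathfrak s}]$. If $SW_Z(\mathfrak s)=0$, this class is zero by Lemma 5.1. So the term for $\mathfrak s$ vanishes, whatever its level.

By hypothesis, each remaining term has level zero, and its fiber over $0\in P$ is finite and regular within the fixed locus. Take $o$ to be supported in a small ball $P'$. The term is then a sum of local contributions, one from each ASD connection or point of $M_{\mathfrak s}$.

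At such a point, the linearized equations are the sum of an invertible invariant part and a complex linear part of complex index $n$. The equivariant Kuranishi construction describes the nearby solutions as the zeros of an equivariant map
$$P'\times\mathbb C^{n+k}\to\mathbb C^k,$$
defined near $P'\times\{0\}$. The local contribution is the integral of $h^{n-1}\mathrm{pr}^*o$ over the link. This link is the zero set in $P'\times\mathbb{CP}^{n+k-1}$ of a section of $\mathcal O(1)^{\oplus k}$.

At an ASD connection, $U(1)$ acts on the model with weight one, and we divide by the stabilizer $\pm1$. So $h$ is twice the hyperplane class. The contribution is $2^{n-1}$ times the sign of the instanton, up to a universal sign. These add up to $\pm2^{n-1}D^w_Z$.

At a reducible, $\zeta\in U(1)$ acts on the slice after composition with the gauge transformation $\mathrm{diag}(\zeta^{-1},\zeta)$ of $L\oplus L^\perp$. It acts by $\zeta^2$ on the normal directions, which come from $\mathrm{Hom}(L,L^\perp)$ and $S^\pm\otimes L^\perp$. So $h$ is the hyperplane class, and the contribution is $\pm1$.

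To find this sign, deform the linearization equivariantly to the sum of the ASD and Dirac operators. The sign is then the Seiberg–Witten sign of the point, multiplied by the sign comparing Donaldson's orientation with the one defined by the splitting $L\oplus L^\perp$. Up to a sign independent of $L$, the latter is $(-1)^{c_1(L)^2}$; see [D1, Section 3] and [FL1, Section 2]. This depends only on $c_1(\mathfrak s)$ modulo torsion. Substituting into (5.1) proves the theorem. ∎

# Part 2. An obstruction to sliceness

## 6. A closed 4-manifold

Suppose, for a contradiction, that $Y=\partial B$ with $B$ as in Theorem 1.3. Put $r=b_2(B)$.

Present the elliptic surface $E(4)$ by a Weierstrass equation $y^2=x^3+a(t)$, where $a$ has degree $24$, one root of multiplicity five, and otherwise simple roots. The simple roots give cusp fibers, and the multiple root gives a fiber of type $II^*$. There is a section of square $-4$. Let $f$ be the class of a fiber.

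Take the union of the section and two cusp fibers, and smooth the two intersection points. The result is a sphere with two singular points, each a cone on $T_{2,3}$. Its class $v$ satisfies $v^2=0$ and $v\cdot f=1$. Its regular neighborhood $N$ is the trace of $0$-surgery on $T_{2,3}\#T_{2,3}$. Write $E(4)=N\cup_{Y_0}C$.

The components of the $II^*$ fiber which miss the section are spheres in $C$. They span a negative definite $E_8$ lattice orthogonal to $f$ and $v$. In the usual coordinates for $E_8$, put
$$\lambda_{12}=(3,1,1,1,0,0,0,0),\quad\lambda_{16}=(3,-1,1,1,2,0,0,0),\quad\lambda_{18}=(3,3,0,0,0,0,0,0).$$
Then $\lambda_j^2=-j$, and $\lambda_{12}\equiv\lambda_{16}$ modulo $2E_8$. No $\lambda_j$ lies in $2E_8$, so by unimodularity each pairs oddly with one of the spheres.

Blow up a point on each of two parallel copies of the core of the 2-handle of $N$, and call the exceptional classes $\varepsilon_1,\varepsilon_2$. Let $W$ be the union of the 0-handle and neighborhoods of the two proper transforms. Its 2-handles are attached with framing $-1$ to two parallel copies of the knot with linking number zero, so $\partial W=Y$. The classes $e_i=v-\varepsilon_i$ form a basis of $H_2(W)$. Write
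$$E(4)\#2\overline{\mathbb{CP}}{}^2=W\cup_YX,\qquad Z=B\cup_YX .$$

The classes $v$ and $f'=f+v-\varepsilon_1-\varepsilon_2$ are orthogonal to both $e_i$, and so belong to $H^2(X)$. They satisfy $(f')^2=0$ and $f'\cdot v=1$. We have the identity
$$kf+a\varepsilon_1+b\varepsilon_2=\big(kf'+(k+a+b)v\big)-(k+a)e_1-(k+b)e_2. \tag{6.1}$$
Taking $(k,a,b)=(0,1,-1)$ shows that $X$ is spin.

The manifold $Z$ has $H_1(Z;\mathbb Z/2)=0$, $b^+=7$, $\sigma=-32-r$ and $2\chi+3\sigma=-r$. In particular $p=-12$ for both $Z$ and $E(4)$.

The whole modification takes place inside $N$. So we also have $Z=N_B\cup_{Y_0}C$, where $\chi(N_B)=2+r$ and $\sigma(N_B)=-r$. Thus
$$\chi(N)+\sigma(N)=\chi(N_B)+\sigma(N_B)=2. \tag{6.2}$$

## 7. Seiberg–Witten invariants

**Lemma 7.1.** *Each graded piece of $\widehat{HM}(Y;\mathbb Q)$ has dimension at most three.*

*Proof.* There is a relatively graded isomorphism $\widehat{HM}\cong HF^-$ [KLT]. By universal coefficients, it suffices to bound $HF^-(Y;\mathbb F)$ for $\mathbb F=\mathbb Z/2$. We use the rational surgery formula of [OS2], in its minus form.

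The knot complex of $T_{2,3}\#T_{2,3}$ is the sum of the staircase of $T_{2,5}$ and one square with sides of length one. So $H_*(A_i^-)$ lies in even degrees. It is $\mathbb F[U]$ for $i\neq0$, and $\mathbb F[U]\oplus\mathbb F$ for $i=0$. On the free part, the vertical and horizontal maps are $U^{V_i}$ and $U^{V_{-i}}$, where $V_0=V_1=1$ and $V_{-1}=2$.

The truncated mapping cone for $-1/2$ surgery has six summands $A^-_{\lfloor s/2\rfloor}$, with $-2\le s\le3$, and seven summands $B^-$. On homology, the cokernel of its map has generators $b_{-3},\dots,b_3$ and relations
$$Ub_{\pm1}=Ub_0,\qquad Ub_{\pm2}=U^2b_{\pm1},\qquad Ub_{\pm3}=U^2b_{\pm2}.$$
Up to a shift, this is $\mathbb F[U]_{(0)}\oplus\mathbb F^2_{(0)}\oplus\mathbb F^2_{(-2)}\oplus\mathbb F^2_{(-4)}$. The kernel is $\mathbb F^2$, and contributes in the opposite parity. ∎

We recall three facts from [KM2, Sections 3, 27 and 39]. Let $V$ be $W$ or $B$. A spin$^c$ structure $\mathfrak t$ on $V$ has a relative invariant $\psi(V,\mathfrak t)\in\widehat{HM}(Y)$.

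- The degree of $\psi(V,\mathfrak t)$ is determined by $c_1(\mathfrak t)^2-2\chi(V)-3\sigma(V)$.
- Because $b^+(X)>1$, each characteristic class $\xi\in H^2(X)$ defines a linear functional $\Theta_\xi$ on $\widehat{HM}(Y;\mathbb Q)$, independent of $V$, with $SW_{V\cup X}(\xi+c_1(\mathfrak t))=\Theta_\xi(\psi(V,\mathfrak t))$.
- Because $b_1(V)=b^+(V)=0$, the image of $\psi(V,\mathfrak t)$ in the Tate group $\overline{HM}(Y;\mathbb Z)\cong\mathbb Z[U,U^{-1}]$ generates its graded piece.

Here we label spin$^c$ structures by their Chern classes, as there is no 2-torsion.

Call $\mathfrak t$ *minimal* if $c_1(\mathfrak t)$ takes the value $\pm1$ on each element of the given basis of $H_2(V)/\mathrm{Tors}$. All minimal structures on $W$ and $B$ give invariants of the same degree.

Let $\psi_+,\psi_0,\psi_-$ be the invariants of $W$ for which $c_1(\mathfrak t)$ takes the values $(1,1)$, $(1,-1)$, $(-1,-1)$ on $(e_1,e_2)$. The basic classes of $E(4)\#2\overline{\mathbb{CP}}{}^2$ are $kf\pm\varepsilon_1\pm\varepsilon_2$ for $k=-2,0,2$, with invariants $1,-2,1$ [FS2, FS3]. By (6.1), the only nonzero values of any $\Theta_\xi$ on our three classes are
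$$\Theta_{\pm2v}(\psi_\pm)=-2,\qquad\Theta_{\pm2f'}(\psi_\pm)=1,\qquad\Theta_0(\psi_0)=-2. \tag{7.1}$$
The three classes are therefore independent, and by Lemma 7.1 they form a basis in their degree. For minimal $\mathfrak t$ on $B$, write
$$\psi(B,\mathfrak t)=a_+(\mathfrak t)\psi_++a_0(\mathfrak t)\psi_0+a_-(\mathfrak t)\psi_- .$$

Let $\mathcal T$ be the set of $\mathfrak t$ on $B$ for which $c_1(\mathfrak t)$ is $+1$ on every basis element. Put $a_\bullet=\sum_{\mathfrak t\in\mathcal T}a_\bullet(\mathfrak t)$ for $\bullet\in\{+,0,-\}$.

**Proposition 7.2.** *Every basic class of $Z$ has the form $\xi+c_1(\mathfrak t)$, with $\mathfrak t$ minimal and $\xi\in\{0,\pm2v,\pm2f'\}$. In particular it has $d=0$. The invariants are*
$$SW_Z(c_1(\mathfrak t))=-2a_0(\mathfrak t),\qquad SW_Z(\pm2v+c_1(\mathfrak t))=-2a_\pm(\mathfrak t),\qquad SW_Z(\pm2f'+c_1(\mathfrak t))=a_\pm(\mathfrak t).$$
*Furthermore, $(a_+,a_0,a_-)\ne(0,0,0)$.*

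*Proof.* For minimal $\mathfrak t$, the list and the values follow from (7.1).

For the other structures we use [OS1, Theorem 1.3]. For a manifold with $b_1=0$ and $b^+>1$, it says the following. If $\mathfrak s$ is basic and $\Sigma$ is an embedded torus of square $-1$ with $\langle c_1(\mathfrak s),\Sigma\rangle\ge3$, then $\mathfrak s+[\Sigma]$ is basic and has larger $d$.

This move lowers the pairing with $\Sigma$ by two, and does not change the pairings with the other basis tori. Starting from a basic class which is not minimal on $B$, repeated moves would produce one which is minimal and has $d>0$. There is none.

Finally, $\mathcal T$ has as many elements as the torsion subgroup of $H^2(B)$, which is an odd number. An odd number of generators of $\mathbb Z$ has nonzero sum. So $\sum_{\mathcal T}\psi(B,\mathfrak t)$ has nonzero image in $\overline{HM}(Y;\mathbb Q)$. ∎

## 8. Flat connections and index calculations

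### 8.1. Critical points

Give $Y_0=\partial N$ the admissible $U(2)$ bundle whose first Chern class is $1$ on $v$. We consider projectively flat connections with fixed determinant, modulo gauge transformations of determinant one.

The manifold $Y_0$ is the union of two trefoil exteriors along a torus. Their meridians are identified with a single curve $\mu$, and their longitudes satisfy $l_1l_2=1$. Our connections correspond to pairs $(\varphi_1,\varphi_2)$ of $SU(2)$ representations of the trefoil group with
$$\varphi_1(\mu)=\varphi_2(\mu),\qquad\varphi_1(l_1)\varphi_2(l_2)=-1.$$
Write the eigenvalues of $\varphi_i(\mu)$ as $e^{\pm\pi ik/12}$, where $0\le k\le12$. Put $h^1=\dim H^1(Y_0;\mathrm{ad})$.

**Lemma 8.1.** *The critical set consists of one circle for each $k\in\{3,5,7,9\}$, with $h^1=1$, and two points for each $k\in\{4,8\}$, with $h^1=0$.*

*Proof.* The trefoil group has one conjugacy class of irreducible representations for each real $k\in(2,10)$ and no others, and these send the Seifert fiber $\mu^6l$ to $-1$ [Kl]. Abelian representations send $l$ to $1$. So $\varphi_1$ and $\varphi_2$ cannot both be abelian.

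If exactly one is abelian, then $\mu^6\mapsto1$, and $k=4$ or $8$. If neither is abelian, then $\mu^{12}\mapsto-1$, so $k$ is an odd integer. In that case there is a circle of gluing parameters.

The separating torus has $H^0(\mathrm{ad})=\mathbb R$ and $H^1(\mathrm{ad})=\mathbb R^2$. Each exterior has $H^1(\mathrm{ad})=\mathbb R$; in the abelian case, this holds because $e^{2\pi i/3}$ is not a root of the Alexander polynomial. Its image in the cohomology of the torus is the annihilator of $\mu^6l_i$ in the irreducible case, and of $l_i$ in the abelian case. The two images are distinct in all cases. The Mayer–Vietoris sequence now gives the values of $h^1$. ∎

### 8.2. Index and energy

Let $V$ have boundary $Y_0$, and attach a cylindrical end. Consider a connection on $V$ with one of these limits, and let $\kappa=-\frac14\int_Vp_1$ be its topological energy. The index of its ASD operator on exponentially decaying sections is
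$$\mathrm{ind}=8\kappa-\tfrac32\big(\chi(V)+\sigma(V)\big)+\tfrac12(\rho-h^1); \tag{8.1}$$
see [MMR, Proposition 8.4.1]. Here $\rho$ is the Atiyah–Patodi–Singer invariant of the adjoint representation. It is normalized so that $\rho(\partial Q)=3\sigma(Q)-\sigma(Q;\mathrm{ad})$ when the flat bundle extends over $Q$.

**Lemma 8.2.** *If $\chi(V)+\sigma(V)=2$, then*
$$8\kappa=\mathrm{ind}+\tfrac56\quad(k=3,9),\qquad 8\kappa=\mathrm{ind}-\tfrac12\quad(k=5,7).$$
*If $k\in\{4,8\}$ and $\mathrm{ind}=0$, then $\kappa\le-\frac18$.*

*Proof.* Blow up each of the two cusps in $N$ three times. The result is a plumbing of seven spheres, with $\chi=8$ and $\sigma=-6$. The central sphere has square $-12$ and meridian $\mu$. It meets two spheres of square $-1$, whose meridians are the two Seifert fibers. Each of these also meets a sphere of square $-2$ and a sphere of square $-3$.

Remove disk bundles around the five disjoint spheres of squares $-2,-2,-3,-3,-12$, and call the result $Q$. Then $\chi(Q)=-2$ and $\sigma(Q)=-1$. The group $\pi_1(Q)$ is the quotient of $\pi_1(Y_0)$ by the two Seifert fibers. All of our adjoint representations kill both fibers, so they extend over $Q$.

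The meridians of the $-2$ and $-3$ spheres on one side generate the image of that trefoil group. On an irreducible side, both have nontrivial holonomy. On an abelian side the image is $\mathbb Z/3$, so the first is trivial and the second is not.

Let $b_i=\dim H^i(Q;\mathrm{ad})$. Since $\pi_1(Y_0)\to\pi_1(Q)$ is onto, we have $b_0=0$ and $b_1\le h^1$. For the same reason,
$$H^3(Q;\mathrm{ad})\cong H_1(Q,\partial Q;\mathrm{ad})\cong H_0(\partial Q;\mathrm{ad}).$$
So $b_3=5$ for odd $k$, and $b_3=7$ for even $k$. The Euler characteristic gives $b_2=b_1+b_3-6$. Hence $\sigma(Q;\mathrm{ad})=0$ for odd $k$, and $|\sigma(Q;\mathrm{ad})|\le1$ for even $k$.

Consider the boundary of the disk bundle over $S^2$ of Euler number $-c$. If the holonomy around the fiber is rotation by $2\pi j/c$, with $0<j<c$, then by [APS, Proposition 2.12]
$$\rho=\frac{4j(c-j)}c-2 .$$
As a check on the sign, the index formula then gives the familiar value $2j-3$ for the reducible instanton on the disk bundle, whose energy is $j^2/4c$.

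Each $-2$ sphere therefore contributes $0$, and each $-3$ sphere contributes $2/3$. The central sphere has $j=k$. Thus
$$\rho(Y_0)=\frac43+\Big(\frac{k(12-k)}3-2\Big)-3-\sigma(Q;\mathrm{ad}).$$
This is $16/3$ for $k=3,9$ and $8$ for $k=5,7$, and (8.1) gives the first assertion.

For $k=4,8$ we get $\rho\ge6$, so $\kappa\le0$ when $\mathrm{ind}=0$. Modulo $\mathbb Z$, the number $4\kappa$ depends only on the limit. We compute it on the plumbing, using the flat connection on $Q$ and reducibles on the disk bundles:
$$4\kappa\equiv\tfrac12+\tfrac13+\tfrac13+\tfrac{16}{12}\equiv\tfrac12\pmod{\mathbb Z}.$$
Hence $\kappa\le-1/8$. ∎

### 8.3. A vanishing theorem

**Proposition 8.3.** *For $w=f'+\lambda_{16}$, we have $D^w_Z=0$.*

*Proof.* We first compute two invariants of $E(4)$. Put $w_0=f+\lambda_{16}$ and $w_1=f+v+\lambda_{18}$, both of square $-16$. Apply Theorem 1.4 with $\Lambda=w_i$, so that $n=1$. The basic classes $-2f,0,2f$ have levels $-1,-1,-1$ for $w_0$, and $0,-1,-2$ for $w_1$. Therefore
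$$D^{w_0}_{E(4)}=0,\qquad D^{w_1}_{E(4)}=\pm1, \tag{8.2}$$
in agreement with the known Donaldson series of $E(4)$ [FS3]. The classes $w_0$ and $w_1$ agree on $N$, while $w_0$ and $w$ agree on $C$.

Now we use the gluing formula along the admissible bundle on $Y_0$ [BD, D2]. It expresses each of these three invariants as the pairing of a Floer chain with a Floer cochain. The chain counts zero-dimensional moduli spaces on $N$ or $N_B$, and the cochain counts those on $C$.

By Lemma 8.1 the critical set is Morse–Bott. So we may choose an arbitrarily small regular perturbation with one critical point near each isolated point and two near each circle. A zero-dimensional moduli space determines a homotopy class of connections with a nearby flat limit, and hence numbers $\mathrm{ind}$ and $\kappa$.

At an isolated point, $\mathrm{ind}=0$. On a circle, the zero eigenvalue of the Hessian becomes positive at one critical point and negative at the other. So $\mathrm{ind}=0$ at one of them, which we call $\beta_k$, and $\mathrm{ind}=-1$ at the other.

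By (6.2) and Lemma 8.2, on both $N$ and $N_B$ we have $\kappa\le-1/48$ unless the limit is $\beta_3$ or $\beta_9$. The topological energy of a perturbed instanton is bounded below by a constant which tends to zero with the perturbations. So, for small perturbations, the chains of $N$ and $N_B$ lie in the span of $\beta_3$ and $\beta_9$.

The circles $k=3$ and $k=9$ are exchanged by tensoring with the nontrivial real line bundle on $Y_0$. This involution has degree four, so $\beta_3$ and $\beta_9$ have different gradings modulo $8$. The chain of $N$ is therefore a multiple of just one of them, say $c\beta$. The second equation of (8.2) shows that $c\ne0$.

Let $\vartheta$ be the cochain of $(C,w_0|_C)$. Because $w_0^2\equiv p\pmod 4$, it is supported in the grading of $\beta$. The first equation of (8.2) gives $c\,\vartheta(\beta)=0$. So $\vartheta$ vanishes on both $\beta_3$ and $\beta_9$, and hence on the chain of $N_B$. This last pairing is $\pm D^w_Z$. ∎

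## 9. Proofs of the main theorems

*Proof of Theorem 1.3.* Fix $\mathfrak t_0\in\mathcal T$. For suitable $\Lambda_0\in H^2(X)$, we apply Theorem 1.4 to $Z$ with
$$w=\Lambda_0,\qquad\Lambda=\Lambda_0+c_1(\mathfrak t_0).$$
The congruence on $\Lambda-w$ holds because $X$ is spin. We have $n=(20+\Lambda_0^2)/4$. A basic class $\xi+c_1(\mathfrak t)$ from Proposition 7.2 has level given by
$$4\ell=\Lambda_0^2+12-2\,\xi\cdot\Lambda_0+\big(c_1(\mathfrak t)-c_1(\mathfrak t_0)\big)^2 .$$
The last term is nonpositive, and vanishes exactly when $\mathfrak t\in\mathcal T$. For fixed $\xi$, the sign $\epsilon$ is the same for all $\mathfrak t\in\mathcal T$.

First take $\Lambda_0=\mp(f'+\lambda_{16})$, so that $n=1$. All levels are nonpositive, and level zero occurs exactly for $\xi=\pm2v$ and $\mathfrak t\in\mathcal T$. Thus
$$\big|D_Z^{f'+\lambda_{16}}\big|=2|a_+|=2|a_-|.$$
By Proposition 8.3, $a_+=a_-=0$.

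Next take $\Lambda_0=\lambda_{16}$. Again $n=1$, and now all levels are negative. Hence $D_Z^{\lambda_{16}}=0$. Since $\lambda_{12}\equiv\lambda_{16}\pmod 2$, we also have $D_Z^{\lambda_{12}}=0$.

Finally take $\Lambda_0=\lambda_{12}$, so that $n=2$. All levels are nonpositive, and level zero occurs exactly for $\mathfrak t\in\mathcal T$. The terms with $\xi\ne0$ add up to a combination of $a_+$ and $a_-$, and so vanish. What remains is
$$0=2D_Z^{\lambda_{12}}=\pm2a_0.$$
Thus $a_+=a_0=a_-=0$, contradicting Proposition 7.2. ∎

*Proof of Theorem 1.1.* The branched double cover of $\mathrm{Wh}_+(K)$ is $S^3_{1/2}(K\#K^r)$, where $K^r$ is the reverse of $K$; see [MO, NST]. Let $J_i$ be the mirror of $K_i$. If the connected sum in the theorem were slice, then
$$\mathop{\#}_{i=1}^s S^3_{-1/2}(J_i\#J_i^r)$$
would bound a $\mathbb Z/2$-homology ball, namely the branched double cover of the slice disk with its orientation reversed.

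Changing a positive crossing of a surgery knot to a negative crossing amounts to attaching a $(-1)$-framed 2-handle along a crossing circle of linking number zero. This circle bounds a genus one surface in the knot exterior, obtained by tubing the crossing disk along the knot. The handle therefore adds a class of square $-1$ represented by an embedded torus. Since the boundary is a homology sphere at every stage, these classes are pairwise orthogonal and the first homology does not change.

Such changes take $J_1\#J_1^r$ to $T_{2,3}\#T_{2,3}$. They also take each of the other $J_i\#J_i^r$ to the unknot, because changing one positive crossing unknots $T_{2,3}$. The resulting 4-manifold contradicts Theorem 1.3. ∎

*Proof of Corollary 1.2.* The mirror of $\mathrm{Wh}_\pm(K)$ is $\mathrm{Wh}_\mp$ of the mirror of $K$. So we may suppose that all crossings of the diagram are negative.

Every projection of a nontrivial knot is also a projection of a trefoil [Ta], and so, after reversing all crossings if necessary, of the left-handed trefoil. Hence Theorem 1.1 applies to any number of copies of $K$, and $\mathrm{Wh}_+(K)$ has infinite order.

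The same crossing changes show that $\tau(K)<0$. By [He], we then have $\tau(\mathrm{Wh}_+(K))=0$ and $\tau(\mathrm{Wh}_-(K))=-1$. Since $\tau$ is a concordance homomorphism, the two doubles are independent. ∎

**Remark 9.1.** This argument says nothing about the doubles of the figure-eight knot. The knot $4_1\#4_1$ is slice, so their branched double covers bound contractible manifolds.
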